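\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathbf e}
\newcommand{\G}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title{The linear Landau limit for a tagged particle\\ in a three-dimensional ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a tagged particle moving according to Newton's laws in an ideal gas. It interacts
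with each gas particle through a smooth potential of finite range and of strength $1/N$. The gas
has density $\nu$ with $1\le\nu\le N$, which includes the weak coupling scaling $\nu=1$ and the
mean field scaling $\nu=N$. We prove that in every dimension $d\ge3$, on the time scale
$N^2/\nu$, the velocity of the tagged particle converges in law to the diffusion associated with
the linear Landau equation. The gas need not be Maxwellian. In the mean field scaling this limit
was known for a Maxwellian gas in dimension $d\ge4$. The proof rests on a strong approximation of
the trajectory which remains valid slightly beyond the time $N^{1/3}$.
\end{abstract}

\noindent\textbf{Keywords:} Landau equation; Rayleigh gas; mean field limit; weak coupling limit;
strong approximation.

\noindent\textbf{MSC2020:} 82C40; 60F17; 60G55; 70F45.

\section{Introduction}

The Landau equation describes a gas whose velocities change through many weak deflections. It is
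expected to follow from Newton's laws in the weak coupling limit and, up to collective effects, as
the long time correction to the mean field limit (see \cite{Spohn,BPS,DSR}). The simplest
mechanical model which displays both its diffusion term and its friction term is a tagged particle
in an ideal gas. There the gas particles ignore each other, but each of them exchanges momentum
with the tagged one.

Bodineau and Le Bris \cite{BL} recently derived the linear Landau equation for this model in the
mean field scaling. Their theorem concerns a gas at equilibrium, in dimension $d\ge4$. The present
paper treats the physical dimension $d=3$. Our main result, Theorem \ref{theo:main}, holds for all
$d\ge3$, for a large class of velocity distributions of the gas, and for all densities between
those of the weak coupling and mean field scalings. We know of no earlier result for this model
in the weak coupling scaling.

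The reason for the limit is simple. The force on the tagged particle is a sum over the gas. Single
out one gas particle $z$, and compare with the motion in the same gas without $z$. If $z$ has come
into range only during the last $L$ units of time, then neither the motion without $z$ nor the
more remote past depends on $z$. Averaging over the position of $z$ removes the leading term.
What is left is the response of the two particles to their own encounter. It has relative size
$1/N$, and it produces the Landau operator.

The difficulty lies in the choice of $L$. The particles which are in range now, and were also in
range a time $L$ ago, fill a phase space volume of order $L^{-d}$. This volume has to be small
compared with $1/N$, so that we need $L\gg N^{1/3}$ when $d=3$. On the other hand, the
trajectories with and without $z$ have to stay close during the time $L$. For $\nu=N$, their
difference $\xi$ roughly solves $\ddot\xi=G_t\xi$, where the gradient $G_t$ of the force has size
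$N^{-1/2}$. A Lipschitz estimate gives
\[
|\xi_t|\le C\,\frac{t^2}{N}\,\exp\big(CtN^{-1/4}\big),
\]
which is useless after the time $N^{1/4}$. Moreover, the obstruction at time $N^{1/3}$ is real.
By then the tagged particle has left its initial line by as much as the range of the potential.

Our way past this point shares one step with the method of Duarte, Laxa, L\"ocherbach and Loukianova
\cite{DLLL}, which was designed for kernel estimators in systems of neurons. They too have to
integrate a kernel along a random trajectory, in a situation where its Lipschitz norm is too
costly. They write the trajectory as a deterministic flow plus a controlled remainder, and they
trade time for space along that flow before the remainder is estimated. Here the flow is a
straight line. Integrating the force along it replaces the time spent near a gas particle by the
inverse of the relative speed. The true path is then reached by an integration by parts which
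costs only the total variation of the remainder (Lemma \ref{lem:line}). This last identity is the
elementary case of nonlinear Young integration, see \cite{CG}. We obtain a strong approximation
\[
X^z_t=X_t+O\big(t^2N^{-1+o(1)}\big)\qquad\text{up to the time}\qquad L=N^{1/3}(\log N)^{1/4},
\]
where $X^z$ and $X$ are the trajectories with and without $z$. This logarithmic margin is enough.

A second point concerns the lack of an invariant measure. By Liouville's theorem, the gas seen
from the tagged particle has an explicit density with respect to a Poisson law, and this density
depends only on the particles met so far. It can therefore be absorbed in the test functional of
the past. Its logarithm has a bounded drift, by the same computation which identifies the drift of
the velocity. Its lower tail is controlled by the identity known from the work of Jarzynski
\cite{Jar}. Our argument does not cover $d=2$, singular potentials, or interactions inside the gas.

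We end with a few words on earlier work. For a particle in a frozen random force field, a diffusion
of the velocity on a sphere was obtained by Kesten and Papanicolaou \cite{KP} for $d\ge3$ and by
D\"urr, Goldstein and Lebowitz \cite{DGL87} for $d=2$; see also \cite{DR,KR}. There is no friction
in these models, since the medium does not react. A heavy particle in an ideal gas leads to an
Ornstein--Uhlenbeck process \cite{DGL81,KL}. Catapano \cite{Cat} derived the linear Landau
equation in a dilute interacting gas near equilibrium, by way of the linear Boltzmann equation.
For the interacting mean field gas, Duerinckx and Saint-Raymond \cite{DSR} identified the
Lenard--Balescu correction on times much shorter than the kinetic one. The work closest to ours is
\cite{BL}. Like its authors, we go through a martingale problem, and the main effort goes into
stability and recollisions.

\medskip\noindent\textbf{Organisation of the paper.}
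Section \ref{sec:2} contains the model, Theorem \ref{theo:main}, and three preliminary results from
which it follows. The strong approximation is stated in Section \ref{sec:3}. Section \ref{sec:4}
gives the proofs, except those of Proposition \ref{prop:good} and Theorem \ref{theo:strong}, which
are in the Appendix.

\medskip\noindent\textbf{General notation.}
We put
\[
\lambda=\log N,\qquad \tau=N^{1/3},\qquad L=\lfloor\tau\lambda^{1/4}\rfloor,\qquad
I=[-\tau\lambda^2,\tau\lambda^2],
\]
and $N$ is always large. The constants $c,C$ do not depend on $N$. We write $a\lesssim b$, or
$a=\tO(b)$, if $|a|\le N^{o(1)}b$, where the $o(1)$ is deterministic and uniform in all variables.
Finally, $\langle V\rangle=(1+|V|^2)^{1/2}$, and $(\dv B)_j=\sum_k\partial_kB_{jk}$ for a matrix
field $B$.

\section{The model, assumptions and main results}\label{sec:2}

\subsection{The model}

Let $d\ge3$ and $K=-\nabla\Phi$. The tagged particle $(X_t,V_t)$ and the gas particles
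$(x_i(t),v_i(t))$ solve
\begin{equation}\label{eq:newton}
\dot X_t=V_t,\qquad \dot V_t=\frac1N\sum_iK(X_t-x_i(t)),\qquad
\dot x_i(t)=v_i(t),\qquad \dot v_i(t)=-\frac1NK(X_t-x_i(t)).
\end{equation}
The initial values of the gas particles are denoted by $z_i=(x_i,v_i)$, and their free motion by
$\bar x_i(t)=x_i+tv_i$.

\begin{assumption}\label{ass}
\begin{enumerate}
\item The potential $\Phi$ is even, of class $C^\infty$, and vanishes outside the unit ball.
\item The function $f>0$ is a probability density on $\R^d$ with $f(v)\le Ce^{-c|v|}$. Its
logarithm is of class $C^3$, with bounded derivatives of orders two and three. We put
$\psi=\nabla\log f$.
\item We have $X_0=0$, and $V_0$ has a density $g_0$. The configuration
$\omega=\sum_i\delta_{z_i}$ is an independent Poisson process of intensity $\nu f(v)\,dx\,dv$,
where $\nu=\nu_N\in[1,N]$. Its law is denoted by $\Pi$.
\end{enumerate}
\end{assumption}

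As long as $|V_t|<N^3$, a gas particle can interact during $[0,t]$ only if its free motion visits
a fixed ball during that time. Almost surely there are finitely many such particles. Thus
\eqref{eq:newton} has a unique solution until the first time $\zeta$ at which $|V_t|\ge N^3$, and
we freeze the system at $\zeta$. The same construction applies to negative times. The proof will
show that freezing does not occur on the time scale of interest, with probability tending to one.

\subsection{Limit process and main result}

For $u\ne0$ and $V\in\R^d$, let
\[
B(u)=\int_0^\infty\!\!\int_{\R^d}K(y)\otimes K(y-su)\,dy\,ds,\qquad D(V)=\int B(V-v)f(v)\,dv .
\]
Since $K$ is odd, $B(u)$ is half the integral over $\R$ of an autocorrelation function. It is
symmetric, nonnegative, and homogeneous of degree $-1$ in $u$. If $\Phi$ is radial, it is the
Landau matrix $c_\Phi|u|^{-1}(\mathrm{Id}-u\otimes u/|u|^2)$. The functions $f$, $\nabla f$ and
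$\nabla^2f$ are bounded and integrable, so $D$ is of class $C^2$ with bounded derivatives. Hence
$\sqrt D$ is Lipschitz \cite[Theorem 5.2.3]{SV}, and the martingale problem for
\[
A\varphi=D:\nabla^2\varphi+2\,\dv D\cdot\nabla\varphi
\]
is well posed. Let $\mathcal V$ be its solution with initial law $g_0$. The law of $\mathcal V_t$
solves the linear Landau equation
\[
\partial_tg(V)=\nabla_V\cdot\int B(V-v)\big(f(v)\nabla g(V)-g(V)\nabla f(v)\big)\,dv .
\]

\begin{theorem}\label{theo:main}
Let $d\ge3$, suppose that Assumption \ref{ass} holds, and put $\Theta=N^2/\nu$. For every $T>0$,
the process $(V_{\Theta t})_{0\le t\le T}$ converges in law in $C([0,T],\R^d)$ to
$(\mathcal V_t)_{0\le t\le T}$ as $N\to\infty$.
\end{theorem}

\begin{remark}
The assumption on $f$ holds for Maxwellians, for finite mixtures of Maxwellians with a common
temperature, and for $f\propto e^{-\langle v\rangle}$. No sign is imposed on $\Phi$.
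\end{remark}

\begin{remark}
One may start instead from the grand canonical Gibbs measure, whose density with respect to $\Pi$
is proportional to $\exp(-\frac1N\sum_i\Phi(x_i))$. The exponent has variance $O(1/N)$ and bounded
exponential moments, so this density tends to $1$ in $L^1(\Pi)$ and the conclusion is unchanged.
\end{remark}

The laws of $V$ and $\mathcal V$ depend on $g_0$ in a contractive way for the total variation
distance. We may therefore assume from now on that $g_0$ is bounded and compactly supported. We
also fix $T$.

\subsection{Study of the drift}

A \emph{state} is a pair $\e=(V,\omega)$, the tagged particle being at the origin. We write $\e_t$
for the state at time $t$, recentred at $X_t$. Let $m(V)=c_d\langle V\rangle^{-d-1}$ be a
probability density, and let $Q=m(V)dV\otimes\Pi$. Put
\[
U_t=\sum_i\big(\log f(v_i)-\log f(v_i(t))\big),\qquad S_t=U_t-\log m(V_t).
\]
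Only the particles which have interacted contribute to $U_t$.

\begin{proposition}\label{prop:density}
The law of $\e_t$, restricted to $\{t<\zeta\}$, has density $g_0(V_0)e^{S_t}$ with respect to $Q$.
Here $V_0$ and $S_t$ are viewed as functions of $\e_t$ by solving \eqref{eq:newton} backwards. The
density is zero if the backward solution is frozen within the time $t$.
\end{proposition}

Next we describe a set of typical states, using free motion only. For a multi-index $\alpha$, let
\[
W_\alpha(s,t,p,q)=\frac1N\sum_i\int_s^t\partial^\alpha K\big(p+r(V+q/\tau)-\bar x_i(r)\big)\,dr,
\qquad \Xi=1+\tau\sup|W_\alpha(s,t,p,q)|,
\]
where the supremum is over $|\alpha|\le2$, over $s,t\in I$ with $|t-s|\le\tau$, and over
$|p|,|q|\le\lambda^7$. Let $\G$ be the set of states such that $|V|\le N^2$ and the following hold.
\begin{enumerate}[(G1)]
\item $\Xi\le\lambda^{3/5}$.
\item No particle with $|v_i|>\lambda^2$ satisfies $|\bar x_i(t)|\le2N^3$ at some $t\in I$.
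\item For all $t\in I$, $|y|\le N^3$, $w\in\R^d$ and $r>0$,
\[
\#\{i:\ |\bar x_i(t)-y|\le3,\ |v_i-w|\le r\}\le\lambda^2\big(1+N\min(1,r^3)\big).
\]
\item For all $t\in I$ and $|y|\le N^3$, we have
$\big|\frac1N\sum_iK(y-\bar x_i(t))\cdot\psi(v_i)\big|\le N^{-2/5}$.
\end{enumerate}
Let $\G^\circ$ be the set of states of $\G$ which remain in $\G$ when any one gas particle is
removed.

\begin{proposition}\label{prop:good}
Uniformly in $|V|\le N^2$, we have $\int\Xi^2\,d\Pi\le C\lambda^{1/8}$ and
$\Pi\big((V,\omega)\notin\G^\circ\big)\le N^{-10}$.
\end{proposition}

We need the drift of two kinds of observables. The first is $Z_t=\varphi(V_t)$, where $\varphi$ is
smooth with bounded derivatives of orders one to three. The second is $Z_t=S_t$. In both cases
\[
\dot Z_t=\frac1N\sum_iK(X_t-x_i(t))\cdot a(V_t,v_i(t)),
\]
with $a=\nabla\varphi(V)$ and $a=\psi(v)-\nabla\log m(V)$ respectively. Note that
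$|a|\le C(1+|v|)$, and that the first two derivatives of $a$ are bounded. Define
\begin{equation}\label{eq:La}
\cL a(V)=\int\Big(\sum_{j,k}B_{jk}(V-v)\,(\partial_{V_k}-\partial_{v_k})a_j(V,v)
+2\,a(V,v)\cdot\dv B(V-v)\Big)f(v)\,dv .
\end{equation}
This function is bounded, because $|u|^{-2}$ is locally integrable. Also $\cL(\nabla\varphi)=A\varphi$.

For $t\in I$ we use a truncated version of $\dot Z_t$, as a function of the initial state:
\[
Y_t(\e)=\frac1N\sum_i\one\{(V,\omega-\delta_{z_i})\in\G,\ |v_i|\le\lambda^2\}\,
K(X_t-x_i(t))\cdot a(V_t,v_i(t)).
\]
Theorem \ref{theo:strong}(i) below, together with (G2) and (G3), shows that $Y_t$ is well defined,
that $|Y_t|\le C\lambda^4$, and that $Y_t=\dot Z_t$ on $\G^\circ$.

We call a solution \emph{regular} on a time interval if
\begin{equation}\label{eq:reg}
|V_t-V_s|\le\lambda^{3/2}\tau^{-2}(\tau+|t-s|)\quad\text{for all $s,t$ in this interval.}
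\end{equation}
Since $\Theta\le N^2$, the velocity varies by less than $N^2/2$ on a regular interval of length at
most $\Theta T+1$. A function $H$ of the state is called \emph{admissible} if $|H|\le1$ and, for
some $n\le\Theta T$, it is a measurable function of the past $(V_s,U_s)_{-n\le s\le0}$ which
vanishes unless the solution is regular on $[-n,0]$. The following estimate is the core of the
paper.

\begin{theorem}\label{theo:drift}
For every admissible $H$ and every $t\in[L,L+1]$,
\[
\Big|\int H\,\big(\Theta\,Y_t-\one_\G\,\cL a(V_t)\big)\,dQ\Big|\le C\lambda^{-1/8}.
\]
\end{theorem}

\section{Strong approximation of the trajectory}\label{sec:3}

Given a state $(V,\omega)$ and a point $z=(x,v)$, we mark with a superscript $z$ all quantities
attached to the state $(V,\omega+\delta_z)$. The trajectory of the added particle is
$(x^z_t,v^z_t)$, and its free motion is $\bar x(t)=x+tv$. Let $\sigma_z$ be the first time
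$t\in[0,L+1]$ at which $|X_t-\bar x(t)|\le1$, with $\sigma_z=\infty$ if there is none. The variable
$\Xi$ always refers to $(V,\omega)$.

\begin{theorem}\label{theo:strong}
Let $(V,\omega)\in\G$ and $z\in\R^{2d}$.
\begin{enumerate}[(i)]
\item With or without $z$, the solution is not frozen on $I$, we have $|X_t|\le N^3$, every gas
particle stays within distance $1/2$ of its free motion, and
\begin{equation}\label{eq:osc}
|V_t-V_s|\le C\,\Xi^2\tau^{-2}(\tau+|t-s|),\qquad s,t\in I.
\end{equation}
Without $z$, we also have $|\dot U_t|\le2N^{-2/5}$ on $I$.
\item Let $t\in[0,L+1]$ and $\ell=(t-\sigma_z)^+$. Then
\[
|X^z_t-X_t|+|x^z_t-\bar x(t)|\lesssim\frac{\ell^2}N,\qquad |V^z_t-V_t|+|v^z_t-v|\lesssim\frac\ell N .
\]
\item With the same notation and $\Delta_t=\frac1N\int_0^tK(X_r-\bar x(r))\,dr$,
\[
|V^z_t-V_t-\Delta_t|+|v^z_t-v+\Delta_t|\lesssim\frac{\ell^2}{N\tau}.
\]
\end{enumerate}
\end{theorem}

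This statement is deterministic. Its proof is given in the Appendix.

\section{Proof of Theorem \ref{theo:drift} and of Theorem \ref{theo:main}}\label{sec:4}

We begin with the change of measure.

\begin{proof}[Proof of Proposition \ref{prop:density}]
Draw $X_0$ independently from a density $\chi$ supported in the unit ball. By translation
invariance, this does not change the law of the recentred process. For $r\in\{0,t\}$, let
$\mathcal Z_r$ be the set of $(x,v)$ such that $|x+(s-r)v|\le2+N^3t$ for some $s\in[0,t]$. Free
transport maps $\mathcal Z_0$ onto $\mathcal Z_t$ and preserves $f(v)\,dx\,dv$. Both sets have the
same finite intensity, say $\mu$.

Along a trajectory with $|X_0|\le1$ and $t<\zeta$, a particle which interacts starts in
$\mathcal Z_0$ and ends in $\mathcal Z_t$. All other particles move freely. In particular, those
outside $\mathcal Z_0$ are carried to an independent Poisson process outside $\mathcal Z_t$. On the
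event that $\mathcal Z_0$ contains $k$ particles, the initial density of the remaining variables is
\[
\chi(X_0)\,g_0(V_0)\,e^{-\mu}\frac{\nu^k}{k!}\prod_{i\le k}f(v_i)
=\chi(X_0)\,g_0(V_0)\,e^{U_t}\,e^{-\mu}\frac{\nu^k}{k!}\prod_{i\le k}f(v_i(t)).
\]
The flow of these $k+1$ particles is invertible and preserves Lebesgue measure. So the
configuration at time $t$ has density $\chi(X_0)g_0(V_0)e^{U_t}$ with respect to
$dX\,dV\otimes\Pi$. The quantities $V_0$, $U_t$ and $X_t-X_0$ are functions of $\e_t$. Integrating
over $X_t$ at fixed $\e_t$ removes $\chi$, and division by $m(V_t)$ gives the claim.
\end{proof}

Recollisions will be handled by the following volume bound.

\begin{lemma}\label{lem:volume}
Let $X$ be a $C^1$ path on $[t-\ell_2,t]$, and let $\osc(\ell)$ be the oscillation of $\dot X$ on
$[t-\ell,t]$. For $0<\ell_1\le\ell_2$, the set of $z$ such that $|\bar x(t)-X_t|\le2$ and
$|\bar x(t-\ell)-X_{t-\ell}|\le1$ for some $\ell\in[\ell_1,\ell_2]$ has Lebesgue measure at most
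\[
C\ell_1^{-d}+C\int_{\ell_1}^{\ell_2}\osc(\ell)\,\ell^{-d}\,d\ell .
\]
\end{lemma}

\begin{proof}
Use $(\bar x(t),v)$ as coordinates. The first one lies in a ball of radius $2$. The second one
satisfies $|v-w(\ell)|\le3/\ell$, where $w(\ell)=(X_t-X_{t-\ell})/\ell$. We have
$|w'(\ell)|\le\osc(\ell)/\ell$. The $r$-neighbourhood of a curve of length $l$ has volume at most
$C(r^d+lr^{d-1})$. Apply this on each dyadic block of $[\ell_1,\ell_2]$ and sum.
\end{proof}

\subsection{Proof of Theorem \ref{theo:drift}}

We use the Mecke formula \cite[Theorem 4.1]{LP}: for a Poisson process $\omega$ of intensity $\mu$,
\[
\E\sum_iF(z_i,\omega)=\int\E\,F(z,\omega+\delta_z)\,\mu(dz).
\]
Since $\Theta\nu/N=N$, it gives
\[
\Theta\int HY_t\,dQ=\int_\G N\int_{|v|\le\lambda^2}H^z\gamma^z f(v)\,dz\;dQ,\qquad
\gamma^z=K(X^z_t-x^z_t)\cdot a(V^z_t,v^z_t).
\]
Fix a state in $\G$. Put
\[
y=X_t-\bar x(t),\qquad u=V_t-v,\qquad \gamma^0=K(y)\cdot a(V_t,v).
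\]
The change of variables $x\mapsto y$ preserves Lebesgue measure. By Theorem \ref{theo:strong}(ii),
both $\gamma^z$ and $\gamma^0$ vanish unless $|y|\le2$. As $\int K=0$, we have
$\int\gamma^0dx=0$. Therefore, all integrals being restricted to $|v|\le\lambda^2$,
\begin{equation}\label{eq:split}
N\int H^z\gamma^zf\,dz=N\int(H^z-H)\,\gamma^zf\,dz+H\,N\int(\gamma^z-\gamma^0)f\,dz .
\end{equation}

\textbf{Step 1.} We bound the first term, which accounts for the memory. Let $s^*$ be the largest
$s\in[0,n]$ such that the solution without $z$ is regular on $[-s,0]$. Let $\mathcal N$ be the set
of $z$ such that $|\bar x(-s)-X_{-s}|\le1$ for some $s\in[0,s^*]$.

If $z\notin\mathcal N$, the added particle does not interact on an open interval containing
$[-s^*,0]$. On that interval $(V,U)$ is the same with and without $z$. If $s^*=n$, this gives
$H^z=H$. If $s^*<n$, neither solution is regular on $[-n,0]$, so that $H^z=H=0$. Thus only
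$z\in\mathcal N$ with $|y|\le2$ contribute.

Apply Lemma \ref{lem:volume} with $\ell_1=t$ and $\ell_2=t+s^*$. For $\ell_1\le\ell\le\tau\lambda^2$,
the bound \eqref{eq:osc} gives $\osc(\ell)\le C\Xi^2\ell/\tau^2$. For larger $\ell$, combining
\eqref{eq:osc}, (G1) and \eqref{eq:reg} gives $\osc(\ell)\le C\lambda^{3/2}\ell/\tau^2$. Since
$d\ge3$ and $\tau^3=N$, the contributing set has measure at most
\[
C\Big(\frac1{L^3}+\frac{\Xi^2}{\tau^2L}+\frac{\lambda^{3/2}}{\tau^3\lambda^2}\Big)
\le\frac CN\,\Xi^2\lambda^{-1/4}.
\]
The function $|\gamma^z|f(v)\le C(1+|v|)f(v)$ is bounded. So the first term of \eqref{eq:split} is
at most $C\Xi^2\lambda^{-1/4}$ in absolute value. By Proposition \ref{prop:good}, its integral over
$\G$ is at most $C\lambda^{-1/8}$.

\textbf{Step 2.} We turn to the second term, and first discard long encounters. Let
$\ell=(t-\sigma_z)^+$ and $\ell_0=N^{1/20}$. If $|y|\le2$ and $\ell\ge1$, then $\bar x$ is within
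distance $2$ of $X$ at the two times $t-\ell$ and $t$. By \eqref{eq:osc}, $|u|\lesssim1/\ell$. Hence
\begin{equation}\label{eq:lag}
\big|\{z:\ |y|\le2,\ \ell\ge r\}\big|\lesssim r^{-3},\qquad r\ge1 .
\end{equation}
Theorem \ref{theo:strong}(ii) gives $N|\gamma^z-\gamma^0|\lesssim\ell^2$ for $\ell\ge1$. Summing
over dyadic values of $\ell$, we obtain
\[
N\int_{\ell>\ell_0}|\gamma^z-\gamma^0|\,f\,dz\lesssim\ell_0^{-1}.
\]

\textbf{Step 3.} Now let $\ell\le\ell_0$. Then $\sigma_z\ge t-\ell_0>0$, and
$K(X_r-\bar x(r))=0$ for $0\le r\le t-\ell_0$. For $0\le s\le\ell_0$, the bound \eqref{eq:osc} gives
\[
X_{t-s}-\bar x(t-s)=y-su+\tO(\ell_0/\tau).
\]
Define
\[
R^0=\int_0^{\ell_0}K(y-su)\,ds,\qquad R^1=\int_0^{\ell_0}s\,K(y-su)\,ds .
\]
Theorem \ref{theo:strong}(iii) and its integral in time show that, up to errors
$\tO(\ell_0^3/\tau)$,
\[
N(V^z_t-V_t)=R^0,\quad N(v^z_t-v)=-R^0,\quad N(X^z_t-X_t)=R^1,\quad N(x^z_t-\bar x(t))=-R^1 .
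\]
By Taylor's formula, $N(\gamma^z-\gamma^0)=\kappa+\tO(\ell_0^3/\tau)$, where
\[
\kappa=\sum_{j,k}\Big(K_j(y)\,R^0_k\,(\partial_{V_k}-\partial_{v_k})a_j(V_t,v)
+2\,a_j(V_t,v)\,\partial_kK_j(y)\,R^1_k\Big).
\]
The function $\kappa$ is defined for all $z$. It vanishes for $|y|>1$, and
$|\kappa|\le C\ell_0^2(1+|v|)$. By \eqref{eq:lag}, its integral over $\{\ell>\ell_0\}$ is
$\tO(1/\ell_0)$. Its integral over $\{|v|>\lambda^2\}$ is smaller than any power of $N$. Together
with Step 2, this yields
\begin{equation}\label{eq:kappa}
N\int_{|v|\le\lambda^2}(\gamma^z-\gamma^0)f\,dz=\iint_{\R^{2d}}\kappa\,f(v)\,dy\,dv+\tO(N^{-1/20}).
\end{equation}

\textbf{Step 4.} It remains to identify the integral. Let $B^0(u)=\int K(y)\otimes R^0\,dy$. Since
$\partial_{u_k}K_k(y-su)=-s\,\partial_kK_k(y-su)$, an integration by parts in $y$ gives
\[
\sum_k\int\partial_kK_j(y)\,R^1_k\,dy=(\dv B^0)_j(u).
\]
So the double integral in \eqref{eq:kappa} is the expression \eqref{eq:La} at $V_t$, with $B^0$ in
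place of $B$. Only $s\le2/|u|$ contributes to $B^0$. Hence $B^0=B$ for $|u|>2/\ell_0$, while
$|B^0|\le C|u|^{-1}$ and $|\dv B^0|\le C|u|^{-2}$ everywhere. Replacing $B^0$ by $B$ thus costs at
most $C/\ell_0$. The second term of \eqref{eq:split} is therefore $H\,\cL a(V_t)+\tO(N^{-1/20})$,
which ends the proof. \qed

\subsection{Proof of Theorem \ref{theo:main}}

Let $\mathcal F_n$ be the $\sigma$-field generated by $(V_s,U_s)_{0\le s\le n}$, and let
$n_T=\lceil\Theta T\rceil$. Fix $\Lambda>0$ larger than the supremum of $-\log m$ on the support of
$g_0$. Let $\rho\ge1$ be the first integer $n$ such that $n=n_T$, or $S_n\ge\Lambda$, or the
solution is not regular on $[0,n]$. This is a stopping time. On $\{n<\rho\}$ we have $n<\zeta$ and
$|V_n|\le N^2$, and the density of Proposition \ref{prop:density} is at most
$\|g_0\|_\infty e^\Lambda$.

\textbf{Step 1.} Let $\cE$ be the event that $\e_n\in\G^\circ$ for all $n<\rho$. By Propositions
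\ref{prop:density} and \ref{prop:good},
\begin{equation}\label{eq:E}
\P(\cE^c)\le C_\Lambda N^{-8}.
\end{equation}
On $\cE$, Theorem \ref{theo:strong}(i) applies to every $\e_n$ with $n<\rho$. It has three
consequences. First, $\zeta>\rho+L$. Second, $V$ and $S$ vary by at most $N^{-1/20}$ on any
subinterval of $[0,\rho+L]$ of length at most $L$. Third, $|V_t-V_s|\le C\lambda^{6/5}/\tau$ for
$s,t\in[0,\rho]$ with $|t-s|\le\tau$, so that the solution is regular on $[0,\rho]$. In particular,
\begin{equation}\label{eq:alt}
\text{on $\cE$, either $S_\rho\ge\Lambda$ or $\rho=n_T$.}
\end{equation}

\textbf{Step 2.} Let $\rho_1\le\rho_2\le\rho$ be integer valued stopping times, and let $\Psi$ be
$\mathcal F_{\rho_1}$-measurable with $|\Psi|\le1$. We claim that, for each observable $Z$ as above,
\begin{equation}\label{eq:mart}
\Big|\E\Big[\one_\cE\,\Psi\Big(Z_{\rho_2}-Z_{\rho_1}
-\frac1\Theta\int_{\rho_1}^{\rho_2}\cL a(V_r)\,dr\Big)\Big]\Big|\le C_\Lambda\lambda^{-1/8},
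\end{equation}
where $C_\Lambda$ does not depend on $\rho_1$, $\rho_2$ or $\Psi$.

Put $H_n=\Psi\one\{\rho_1\le n<\rho_2\}$. This variable is $\mathcal F_n$-measurable and vanishes
unless $n<\rho$. The path $(V_s,U_s)_{0\le s\le n}$ is determined by the past of the state $\e_n$,
through a shift of time and the subtraction of a constant from $U$. Hence
\[
H_n\,g_0(V_0)\,e^{S_n}\big/\big(\|g_0\|_\infty e^\Lambda\big),
\]
viewed as a function of $\e_n$, is admissible. By Proposition \ref{prop:density} and Theorem
\ref{theo:drift}, for $t\in[L,L+1]$,
\[
\Big|\E\Big[H_n\Big(Y_t(\e_n)-\frac1\Theta\one_\G(\e_n)\,\cL a(V_{n+t})\Big)\Big]\Big|
\le\frac{C_\Lambda\lambda^{-1/8}}\Theta .
\]
Integrate over $t$ and sum over $n<n_T$. The resulting random variable is bounded by
$CN^2\lambda^4$, so by \eqref{eq:E} we may restrict it to $\cE$. There it equals
\[
\Psi\int_{\rho_1+L}^{\rho_2+L}\Big(\dot Z_r-\frac1\Theta\cL a(V_r)\Big)dr .
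\]
By Step 1, removing the shift by $L$ costs at most $CN^{-1/20}+CL/\Theta$. This proves
\eqref{eq:mart}.

\textbf{Step 3.} We remove the stopping. Apply \eqref{eq:mart} to $Z=S$, with $\rho_1=0$,
$\rho_2=\rho$ and $\Psi=1$. As $\cL a$ is bounded, we get
$\limsup_N\E[\one_\cE S_\rho]\le C$, with $C$ independent of $\Lambda$. By \eqref{eq:alt}, $S_\rho$
can be negative on $\cE$ only if $\rho=n_T$. Hence Proposition \ref{prop:density} gives
\[
\E[\one_\cE S_\rho^-]\le\E\big[e^{-S_{n_T}}\one\{n_T<\zeta\}\big]\le\|g_0\|_\infty .
\]
Markov's inequality, \eqref{eq:E} and \eqref{eq:alt} now yield
\begin{equation}\label{eq:nostop}
\limsup_{N\to\infty}\P\big(\cE^c\cup\{\rho<n_T\}\big)\le C/\Lambda .
\end{equation}

\textbf{Step 4.} We prove tightness, first for the stopped process $t\mapsto V_{\Theta t\wedge\rho}$.
By Step 1, it is enough to consider integer times. Take $\varphi=\langle\cdot\rangle$ in
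\eqref{eq:mart}, with $\rho_1=0$, and with $\rho_2$ the minimum of $\rho$ and the first integer at
which $|V|\ge R$. This gives
\[
\limsup_{N\to\infty}\P\Big(\max_{n\le\rho}|V_n|\ge R\Big)\le C/R .
\]
Next, cover the ball of radius $R$ by finitely many balls $B(w_k,\varepsilon)$. Choose smooth
$\varphi_k\ge0$ equal to $0$ on $B(w_k,\varepsilon)$ and to $1$ outside $B(w_k,2\varepsilon)$. If
$\rho_2\le\rho_1+\delta\Theta+1$, then \eqref{eq:mart} with
$\Psi=\one\{V_{\rho_1}\in B(w_k,\varepsilon)\}$ shows that
\[
\limsup_{N\to\infty}\P\big(|V_{\rho_1}|\le R,\ |V_{\rho_2}-V_{\rho_1}|>3\varepsilon\big)
\le C_{R,\varepsilon}\,\delta .
\]
These two bounds are the conditions of Aldous' criterion \cite{Aldous}. The paths being continuous,
the stopped process is tight in $C([0,T],\R^d)$. Since $\Lambda$ is arbitrary in
\eqref{eq:nostop}, so is $(V_{\Theta t})_{t\le T}$.

\textbf{Step 5.} Let $\widetilde V$ be a limit point. Let $0\le s<t\le T$ and
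$\varphi\in C_c^\infty$, and let $F$ be a continuous functional of the path on $[0,s]$ with
$|F|\le1$. Apply \eqref{eq:mart} with
\[
\rho_1=\lceil\Theta s\rceil\wedge\rho,\qquad \rho_2=\lceil\Theta t\rceil\wedge\rho,\qquad
\Psi=F\big((V_{\Theta r})_{r\le s}\big)\one\{\lceil\Theta s\rceil\le\rho\}.
\]
Using \eqref{eq:nostop} and letting $N\to\infty$, we find
\[
\Big|\E\Big[F(\widetilde V)\Big(\varphi(\widetilde V_t)-\varphi(\widetilde V_s)
-\int_s^tA\varphi(\widetilde V_r)\,dr\Big)\Big]\Big|\le C/\Lambda .
\]
Let $\Lambda\to\infty$. Then $\widetilde V$ solves the martingale problem for $A$ with initial law
$g_0$, and so has the law of $\mathcal V$. \qed

\section{Appendix}

\subsection{Proof of Proposition \ref{prop:good}}

We use Bernstein's inequality for a Poisson process of intensity $\mu$. If $\int F\,d\mu=0$,
$|F|\le b$ and $\int F^2d\mu\le\sigma^2$, then
\[
\P\Big(\Big|\sum_iF(z_i)\Big|>r\Big)\le2\exp\Big(-\frac{r^2}{2\sigma^2+2br/3}\Big),\qquad
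\Big\|\sum_iF(z_i)\Big\|_{k}\le C(\sqrt k\,\sigma+kb)\quad(k\ge2).
\]

We start with $\Xi$. The sum $W_\alpha(s,t,p,q)$ is centred, since $\int\partial^\alpha K=0$. Its
terms are bounded by $C|t-s|/N$. Let $u=V+q/\tau-v$. The change of variables $r\mapsto r|u|$ along
the relative motion gives
\[
\sup_x\int_s^t|\partial^\alpha K|(x+ru)\,dr\le\frac C{|u|},\qquad\text{while}\qquad
\int\!\!\int_s^t|\partial^\alpha K|(x+ru)\,dr\,dx=C|t-s| .
\]
Now $\nu\le N$, and $\int f(v)|w-v|^{-1}dv$ is bounded uniformly in $w$. So the variance is at most
$C|t-s|/N$. For $2\le k\le\tau$ and $|t-s|\le3\tau$, it follows that
\[
\|\tau W_\alpha(s,t,p,q)\|_k\le C\sqrt k\,(|t-s|/\tau)^{1/2}.
\]
The same bound holds for the derivatives with respect to $p$ and to $\lambda^2q$. The latter only
add a bounded factor $r/(\tau\lambda^2)$ to the integrand.

Thus, on a unit cube in the $2d+2$ variables $(s/\tau,t/\tau,p,\lambda^2q)$, the continuous field
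$\tau W_\alpha$ is $\frac12$-H\"older in $L^k$, with constant $C\sqrt k$. For $k\ge8(d+1)$, dyadic
chaining bounds the $L^k$ norm of its supremum on the cube by
\[
C\sqrt k\sum_{j\ge0}2^{j(2d+2)/k}\,2^{-j/2}\le C\sqrt k .
\]
At most $\lambda^C$ cubes cover the range of the parameters, whence
$\|\Xi\|_k\le C\sqrt k\,\lambda^{C/k}$. A large fixed $k$ gives the first claim. The choice
$k=c\lambda^{6/5}$ gives $\Pi(\Xi>\frac12\lambda^{3/5})\le e^{-c\lambda^{6/5}}$.

The expected number of particles violating (G2) is at most $N^Ce^{-c\lambda^2}$. On (G2), only
velocities $|v_i|\le\lambda^2$ enter (G3) and (G4).

For (G3), we may therefore move $(t,y,w)$ to a bounded grid of mesh $N^{-2}$, and round $r$ up to a
dyadic number in $[1/N,1]$ or to infinity. This enlarges the two radii by a bounded factor. There
remain $N^C$ Poisson variables, with means at most $C(1+N\min(1,r^3))$. Each exceeds its threshold
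with probability at most $e^{-c\lambda^2}$.

For (G4), the sum restricted to $|v_i|\le\lambda^2$ is centred. It has variance at most $C/N$, and
its terms are bounded by $C\lambda^2/N$. It exceeds $\frac14N^{-2/5}$ in absolute value with
probability at most $2e^{-cN^{1/5}}$. On (G3) it is Lipschitz in $(t,y)$ with constant $\lambda^C$.
A union bound over the same grid shows that (G4) holds with half its threshold, outside an event of
probability smaller than any power of $N$.

Finally, removing one particle preserves (G2) and (G3). It changes $\Xi$ by at most $C\tau^2/N$, and
the sum in (G4) by at most $C\lambda^2/N$. The second claim follows. \qed

\subsection{Proof of Theorem \ref{theo:strong}}

Fix $(V,\omega)\in\G$ and put $h=\tau/(C_0\Xi)$, where $C_0\ge1$ is a large constant depending only
on $d$. The index $i$ runs over the particles of $\omega$. The next lemma passes from straight
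lines to curved paths.

\begin{lemma}\label{lem:line}
Let $P$ be a $C^1$ path on $[s,t]\subset I$. Suppose that $t-s\le h$ and that
$|\dot P_r-\dot P_s|\le1/h$ on $[s,t]$. Suppose also that $p=P_s-s\dot P_s$ and
$q=\tau(\dot P_s-V)$ satisfy $|p|,|q|\le\lambda^6$. Then, for $|\alpha|\le1$,
\[
\Big|\frac1N\sum_i\int_s^t\partial^\alpha K(P_r-\bar x_i(r))\,dr\Big|\le(1+d)\frac\Xi\tau
=\frac{1+d}{C_0h}.
\]
\end{lemma}

\begin{proof}
Write $P_r=p+r(V+q/\tau)+y_r$. Then $y_s=0$ and $\int_s^t|\dot y_r|\,dr\le1$. Differentiating
$r\mapsto W_\alpha(s,r,p+y_r,q)$, we see that the sum in the statement equals
\[
W_\alpha(s,t,p+y_t,q)-\int_s^t\nabla_pW_\alpha(s,r,p+y_r,q)\cdot\dot y_r\,dr .
\]
Both terms are controlled by the definition of $\Xi$.
\end{proof}

\textbf{Step 1: proof of (i).} We treat either of the two systems for $t\ge0$; negative times are
symmetric. Every gas particle has acceleration at most $C/N$. On $I$ it therefore stays within
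$C\tau^2\lambda^4/N\le1/2$ of its free motion. Suppose that, for some $t^+\le\tau\lambda^2$,
\begin{equation}\label{eq:boot}
|V_t-V_s|\le1/h\qquad\text{whenever $0\le s\le t\le t^+$ and $t-s\le h$.}
\end{equation}
By (G1), the velocity then oscillates by at most $\lambda^4/\tau$ on $[0,t^+]$. Consequently
$|X_t|\le N^3$, and $X$ satisfies the hypotheses of Lemma \ref{lem:line} on each subinterval of
length at most $h$.

Call $i$ \emph{near} at time $t$ if $|\bar x_i(t)-X_t|\le3$. A particle interacts only while it is
near. Let $\ell_i(t)$ be the time elapsed since $i$ was first near, with $\ell_i(t)=0$ before that.
Then
\begin{equation}\label{eq:defl}
|x_i(t)-\bar x_i(t)|\le C\ell_i(t)^2/N,\qquad |v_i(t)-v_i|\le C\ell_i(t)/N .
\end{equation}
If $i$ is near at time $t$ and $\ell_i(t)\ge\ell\ge1$, then
$|v_i-V_t|\le6/\ell+\lambda^4/\tau\le\lambda^7/\ell$. By (G3), the number of such particles is
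$\tO(1+N\ell^{-3})$. The total number of near particles is $\tO(N)$. Summing over dyadic
$\ell\le\tau\lambda^2$ gives
\begin{equation}\label{eq:sum}
\sum_{i\text{ near at }t}(1+\ell_i(t))^2\lesssim N .
\end{equation}
The added particle, if present, exerts a force at most $C/N$. By \eqref{eq:defl} and
\eqref{eq:sum},
\[
\dot V_t=\frac1N\sum_iK(X_t-\bar x_i(t))+\tO(1/N).
\]
For $s,t$ as in \eqref{eq:boot}, Lemma \ref{lem:line} now gives
\[
|V_t-V_s|\le\frac{1+d}{C_0h}+\tO(h/N)\le\frac1{2h}.
\]
By continuity, \eqref{eq:boot} holds with $t^+=\tau\lambda^2$, and \eqref{eq:osc} follows. Finally,
by \eqref{eq:defl}, \eqref{eq:sum} and (G2), the derivative $\dot U_t$ differs by $\tO(1/N)$ from
the sum in (G4) at $y=X_t$. This proves (i).

\textbf{Step 2: the equation for the difference.} From now on, the word ``near'' and the times
$\ell_i$ refer to the system without $z$. The two solutions agree until $\sigma_z$, so we may
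assume $\sigma_z<t\le L+1$. The bounds on $x^z_t$ and $v^z_t$ in (ii) are immediate. Put
\[
\xi_r=X^z_r-X_r,\qquad \xi_i(r)=x_i^z(r)-x_i(r),\qquad M_r=\sup_{s\le r}|\xi_s|,
\]
and suppose for the moment that $M_t\le1$.

Then, in both systems, $i$ interacts only while it is near. So \eqref{eq:defl} holds for $x_i^z$ as
well. Moreover, $\xi_i$ vanishes until $i$ is first near, and
$|\ddot\xi_i|\le C(|\xi|+|\xi_i|)/N$. As $L^2/N\to0$, this gives
\[
|\xi_i(r)|\le C\ell_i(r)^2M_r/N .
\]
For each $i$, the mean value formula now yields
\[
K(X^z_r-x^z_i(r))-K(X_r-x_i(r))
=\int_0^1\nabla K(X_r+\theta\xi_r-\bar x_i(r))\,d\theta\ \xi_r+O\big(\ell_i(r)^2M_r/N\big),
\]
and the error vanishes unless $i$ is near. Summing and using \eqref{eq:sum}, we obtain
\begin{equation}\label{eq:xi}
\ddot\xi_r=G_r\xi_r+\frac1NK(X^z_r-x^z_r)+\tO(M_r/N),\qquad
G_r=\int_0^1\frac1N\sum_i\nabla K(X_r+\theta\xi_r-\bar x_i(r))\,d\theta .
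\end{equation}
The path $X+\theta\xi$ is a convex combination of $X$ and $X^z$. By Step 1, it satisfies the
hypotheses of Lemma \ref{lem:line}. Therefore, with $C_1$ depending only on $d$,
\begin{equation}\label{eq:G}
\Big|\int_s^rG_{r'}\,dr'\Big|\le\frac{C_1}{C_0h}\qquad\text{for }0\le s\le r\le t\text{ with }r-s\le h .
\end{equation}

\textbf{Step 3: proof of (ii).} Let $b=\min(\ell,h)$ and
$E_r=\sup_{s\le r}(|\xi_s|+b|\dot\xi_s|)$, so that $E_{\sigma_z}=0$. For
$\sigma_z\le s\le r\le\min(s+b,t)$, an integration by parts and \eqref{eq:G} give
\begin{equation}\label{eq:Gxi}
\Big|\int_s^rG_{r'}\xi_{r'}\,dr'\Big|
\le\frac{C_1}{C_0h}\Big(|\xi_r|+\int_s^r|\dot\xi_{r'}|\,dr'\Big)\le\frac{2C_1}{C_0h}E_r .
\end{equation}
Integrate \eqref{eq:xi}, and use $b\le h$ and $b^2/N\le1/\tau$. We find
\[
b|\dot\xi_r|\le E_s+\Big(\frac{2C_1}{C_0}+o(1)\Big)E_r+\frac{Cb^2}N,\qquad
|\xi_r|\le E_s+b\sup_{[s,r]}|\dot\xi| .
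\]
For $C_0$ large, this implies $E_r\le6E_s+Cb^2/N$. The number of intervals of length $b$ needed to
cover $[\sigma_z,t]$ is at most
\[
1+\frac{L+1}h\le C\lambda^{1/4+3/5}=o(\log N).
\]
Hence $E_t\lesssim b^2/N$. This gives $|\xi_t|\lesssim\ell^2/N$ and $|\dot\xi_t|\lesssim\ell/N$. It
also gives $M_t\lesssim1/\tau$, so by continuity the assumption $M_t\le1$ holds on all of $[0,L+1]$.
This proves (ii).

\textbf{Step 4: proof of (iii).} If $\ell\ge h$, then $\tau\lesssim\ell$, and the claim follows from
(ii) and $|\Delta_t|\le C\ell/N$. Let $\ell<h$. By (ii),
\[
\frac1N\int_{\sigma_z}^tK(X^z_r-x^z_r)\,dr=\Delta_t+\tO(\ell^3/N^2).
\]
The left hand side equals $v-v^z_t$, which settles the estimate for the added particle. For the
tagged particle, integrate \eqref{eq:xi} over $[\sigma_z,t]$. By \eqref{eq:Gxi}, the first term
contributes $\tO(\ell^2/(N\tau))$. The last term contributes $\tO(\ell^3/N^2)$, which is smaller.
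This completes the proof. \qed

\end{document}
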